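\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=black,citecolor=blue,urlcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\fH}{\mathfrak H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\Bt}{\mathcal B^{\triangle}}
\newcommand{\Bs}{\mathcal B^{\Box}}
\newcommand{\Bl}{\mathcal B^{\Box}_{\rm loc}}
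\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Incompressibility of the bosonic Laughlin liquid]
{Incompressibility of the bosonic Laughlin liquid:\\ the yrast curve and general traps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to universal constants, the yrast curve of $N$ bosons with
contact interaction in the lowest Landau level. Its kink at the Laughlin state
survives the limit $N\to\infty$, which answers a question of Lewin and
Seiringer. We also show that in a general smooth trap the ground state is
asymptotically a zero mode of the interaction, once the coupling exceeds a
threshold that does not depend on $N$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theory of the fractional quantum Hall effect rests on the assertion that
Laughlin's liquid \cite{La83} is \emph{incompressible}: raising its density
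costs an energy proportional to the amount of excess matter. The same behaviour
is predicted for rapidly rotating Bose gases. The standard models in which to
test this assertion are Haldane's pseudopotential Hamiltonians \cite{Ha83},
which have the Laughlin functions as exact zero modes.

Much of the mathematical work on these Hamiltonians concerns their spectral
gap. A gap shows that every compression costs an energy of order one, however
many particles are involved. It does not by itself show that the liquid can
resist a pressure, since the work done by a pressure is proportional to the
number of particles. In this paper we prove the required extensive bound for
the bosonic liquid at filling factor $1/2$.

The method comes from the theory of Markov chains. To bound the Ricci curvature
of the Bernoulli--Laplace and random transposition models, Erbar, Maas and
Tetali \cite{EMT15} write a Bochner-type quantity as a sum over pairs of
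moves. They then estimate separately the diagonal terms, the triangles and the
squares. We apply this decomposition to the square of the Hamiltonian. The
diagonal terms and the triangles turn out to measure the energy released when a
colliding pair is deleted from the system. The squares measure the interaction
energy that is left behind, and only the part located near the deleted pair is
needed.

\subsection{Bosons in the lowest Landau level}

Throughout, $\dd z$ is Lebesgue measure on $\C=\R^2$ divided by $\pi$. Let
$\fH_N\subset L^2(\C^N)$ be the space of functions
\[
 \Psi(z_1,\dots,z_N)=F(z_1,\dots,z_N)\,e^{-\frac12\sum_j|z_j|^2}
\]
with $F$ entire and symmetric. Let $P_{ij}$ be the operator that replaces both
$z_i$ and $z_j$ by $(z_i+z_j)/2$ in the entire factor. It is an orthogonal
projection on $\fH_1^{\otimes N}$, and a multiple of the compression of
$\delta(z_i-z_j)$ to that space. The \emph{contact interaction} is
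\[
 H=\sum_{1\le i<j\le N}P_{ij}\qquad\text{on }\fH_N\;.
\]
It commutes with the angular momentum $\cL$, which acts on $F$ as
$\sum_jz_j\partial_{z_j}$. A state belongs to $\ker H$ exactly when $F$ is
divisible by
\[
 F_{\rm Lau}=\prod_{i<j}(z_i-z_j)^2\;.
\]
Hence $\cL\ge N(N-1)$ on $\ker H$, with equality only for the \emph{Laughlin
state} $F_{\rm Lau}$. Lewin and Seiringer \cite{LS09} derived this model from
the Schr\"odinger operator of a rotating Bose gas.

The gap conjecture for such Hamiltonians is discussed in
\cite[Appendix A]{Ro19}. The following results are the closest to ours.
\begin{itemize}
\item Nachtergaele, Warzel and Young \cite{NWY21} and Warzel and Young
\cite{WY23} proved gaps for truncated pseudopotentials on thin cylinders. The
second paper also bounds an analogue of the yrast line in the truncated model.
\item Lemm, Nachtergaele, Warzel and Young \cite{LNWY24} bounded the cost of
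one additional particle on a torus from below in terms of the neutral gap.
\item For fermions at filling $1/3$ on the sphere, a gap for the untruncated
Hamiltonian was proved in \cite{OAI26a}. Further lower bounds on Laughlin gaps
are due to Gao \cite{Ga26} and to Scheer and Khalaf \cite{SK26}. In
\cite{OAI26b} the fermionic gap is shown to persist under weak bounded
one-body potentials. That theorem also controls an extensive perturbation. It
concerns the sphere at the Laughlin flux, where the zero mode is unique.
\end{itemize}
Our proofs do not use any of these results.

\subsection{The yrast curve}

Let $\Delta_N(L)$ be the lowest eigenvalue of $H$ among the states of $\fH_N$
with $\cL=L$. Following \cite{LS09}, the \emph{yrast curve} $Y_N$ is the
largest convex function on $[0,\infty)$ that lies below $\Delta_N$ at the
integers. It vanishes for $L\ge N(N-1)$, and it determines the ground state
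energy in an isotropic harmonic trap at every coupling.

\begin{theorem}[Order of the yrast curve]\label{thm:yrast}
There is a universal constant $c>0$ such that, for all $N\ge2$ and
$0\le L\le N(N-1)$,
\[
 c\,\Big(\frac{N^3}{N+L}-N\Big)~\le~Y_N(L)~\le~6\,\Big(\frac{N^3}{N+L}-N\Big)\;.
\]
\end{theorem}

In terms of the filling factor $\nu=N^2/(2N+2L)$, the interaction energy per
particle is therefore comparable to $(2\nu-1)_+$, uniformly in $N$.

The value of $\Delta_N(L)$ is known exactly for $L\le N$, see \cite{PB01}, and
Lieb, Seiringer and Yngvason \cite{LSY09} showed that mean-field theory
describes the range $L\ll N^2$. The new part of the theorem is the lower bound
for $L$ of order $N^2$. Lewin and Seiringer \cite[Section 2.2]{LS09} asked
whether the left derivative of $s\mapsto Y_N(sN^2)/N$ at the Laughlin point
stays away from zero as $N\to\infty$. By Theorem~\ref{thm:yrast} it lies in
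$[-6,-c]$ for every $N$. In particular, the Laughlin state is the only ground
state of $gH+\cL/N$ whenever $g>1/c$. For comparison, a spectral gap $\gamma$
gives directly a slope of size $\gamma/N$.

\subsection{General traps}

Consider now a trap of arbitrary shape, varying on the scale $\sqrt N$ of the
droplet:
\begin{equation}\label{eq:trap}
 gH+\sum_{j=1}^NU\big(z_j/\sqrt N\big)\;,
\end{equation}
understood as a quadratic form on $\fH_N$. The two terms no longer commute.

\begin{theorem}[The Laughlin phase at fixed coupling]\label{thm:trap}
Let $U\in C^2(\R^2)$ be positive and tend to infinity at infinity, and suppose
that $|\nabla U|\le AU$ and $\|D^2U\|\le A^2U$. There is $g_0=g_0(U)$ such
that, for $g\ge g_0$ and $N\ge CA^2$, every normalised ground state $\Psi$ of
\eqref{eq:trap} satisfies
\[
 \tfrac1{13}\dist(\Psi,\ker H)^2~\le~\ip{\Psi,H\Psi}~\le~\frac{CA^4}{N}\;.
\]
Here $C$ is a universal constant.
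\end{theorem}

Adding a constant to $U$ does not change the ground states. The theorem thus
covers all confining $C^2$ potentials with bounded Hessian, as well as the
quadratic-plus-quartic traps of \cite{RSY14}.

Lieb, Rougerie and Yngvason \cite{LRY19} and Rougerie and Yngvason \cite{RY18}
analysed the response of the liquid to such potentials, taking the restriction
to $\ker H$ as their starting point. The usual justification of this
restriction, as in \cite{RSY14}, compares the total potential energy with the
spectral gap, and needs $g\to\infty$ with $N$. Theorem~\ref{thm:trap} shows
that a fixed coupling suffices. A threshold of order one is also necessary,
see Lemma~\ref{lem:sharp}. We have not optimised the constants, and the value
of $c$ given by the proof is very small.

\section{Preliminaries on the lowest Landau level}\label{sec:prelim}

The letter $C$ denotes universal constants that may change from line to line.
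In this section and the next, $\Psi$ is a normalised vector in $\fH_n$.

\subsection{Pair operators and densities}

The functions $e_j(z)=z^je^{-|z|^2/2}/\sqrt{j!}$, $j\ge0$, form an orthonormal
basis of $\fH_1$. Let $a_j$ be the corresponding bosonic annihilation
operators. On two particles we have $P_{12}=\sum_p|v_p\rangle\langle v_p|$,
where
\[
 v_p(z_1,z_2)=e_p\Big(\frac{z_1+z_2}{\sqrt2}\Big)\,
              e_0\Big(\frac{z_1-z_2}{\sqrt2}\Big)\;.
\]
Let $B_p\Psi\in\fH_{n-2}$ be $\binom n2^{1/2}$ times the partial inner product
of $\Psi$ with $v_p$ in the first two variables. Then
\[
 H=\sum_{p\ge0}B_p^*B_p\;,\qquad B_0=a_0^2/\sqrt2\;,\qquad B_1=a_0a_1\;.
\]

The orthogonal projection of $L^2(\C)$ onto $\fH_1$ has the kernel
\[
 \Pi(z,u)=e^{z\bar u-|z|^2/2-|u|^2/2}\;,\qquad |\Pi(z,u)|=e^{-|z-u|^2/2}\;.
\]
Let $a(z)$ be the annihilation operator of the unit vector $\Pi(\cdot,z)$, so
that $a(z)\Psi=\sqrt n\,\Psi(z,\cdot)$. We shall use the densities
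\[
 \rho(z)=\|a(z)\Psi\|^2\;,\qquad \rho_2(z,u)=\|a(u)a(z)\Psi\|^2\;,\qquad
 q(z)=\rho_2(z,z)\;.
\]
In the variables $z_1=x+r$, $z_2=x-r$ we have $\dd z_1\dd z_2=4\dd x\dd r$ and
\begin{equation}\label{eq:P}
 (P_{12}\Psi)(x+r,x-r,\cdot)=e^{-|r|^2}\Psi(x,x,\cdot)\;.
\end{equation}
It follows that $\ip{\Psi,H\Psi}=\int q$, that is, $H=\int a(z)^{*2}a(z)^2\dd z$.

\begin{lemma}[Density bounds]\label{lem:dens}
Put $m=\rho+q/2$. For all $z,u\in\C$,
\[
 \rho^2-\rho\le q\le n\rho\;,\qquad \rho\le1+q/2\;,\qquad
 \rho_2(z,u)\le m(z)+m(u)\;.
\]
\end{lemma}

\begin{proof}
The operator $n_z=a(z)^*a(z)$ has spectrum in $\{0,\dots,n\}$, and $\rho(z)$
and $q(z)$ are the expectations of $n_z$ and $n_z(n_z-1)$. This gives the
first claim, and the second is the inequality $(n_z-1)(n_z-2)\ge0$. The
commutation relations give
\[
 \rho_2(z,u)=\ip{n_z\Psi,n_u\Psi}-\Pi(z,u)\ip{a(z)\Psi,a(u)\Psi}\;.
\]
Since $\|n_z\Psi\|^2=q(z)+\rho(z)$, the last claim follows from the
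Cauchy--Schwarz inequality.
\end{proof}

\subsection{Centre of mass and translations}

An orthogonal change of the variables $z_j$ preserves both the measure and the
Gaussian factor. Let $0<\sigma<1$ and
\[
 \zeta=\sqrt{1-\sigma}\,Z+\sqrt\sigma\,\xi\;,\qquad
 \zeta'=\sqrt\sigma\,Z-\sqrt{1-\sigma}\,\xi\;.
\]
With $b^\sigma_p(\ell)=\binom p\ell\sigma^\ell(1-\sigma)^{p-\ell}$, the
binomial theorem yields
\begin{equation}\label{eq:binom}
\begin{aligned}
 e_p(\zeta)e_0(\zeta')&=\sum_{\ell=0}^p\sqrt{b^\sigma_p(\ell)}\;e_{p-\ell}(Z)e_\ell(\xi)\;,\\
 e_{p-1}(\zeta)e_1(\zeta')&=\sum_{\ell=0}^p
 \frac{p\sigma-\ell}{\sqrt{p\sigma(1-\sigma)}}\sqrt{b^\sigma_p(\ell)}\;e_{p-\ell}(Z)e_\ell(\xi)\;.
\end{aligned}
\end{equation}

For $x\in\C$ the magnetic translation $\tau_x$ is the unitary operator on
$\fH_1$ given by $F(z)\mapsto e^{z\bar x-|x|^2/2}F(z-x)$. We use the same
symbol for its tensor powers. The orthogonality relations of the Heisenberg
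group \cite[Chapter 1]{Fo89} state that
$\int\tau_x|e_i\rangle\langle e_j|\tau_x^*\dd x=\delta_{ij}\,\mathrm{Id}$. On $k$
particles, $\tau_x$ acts only on the variable $Z=(z_1+\dots+z_k)/\sqrt k$, as
the translation by $\sqrt k\,x$. Thus, if $\phi,\phi'$ are states in the $k-1$
variables orthogonal to $Z$, then
\begin{equation}\label{eq:average}
 \int\tau_x\,|e_i(Z)\phi\rangle\langle e_j(Z)\phi'|\,\tau_x^*\dd x
 =\frac{\delta_{ij}}{k}\;\mathrm{Id}_Z\otimes|\phi\rangle\langle\phi'|\;.
\end{equation}

\subsection{Slowly varying weights}

\begin{definition}
A positive function $w\in C^2(\R^2)$ is \emph{$\delta$-slow} if
$|\nabla w|\le\delta w$ and $\|D^2w\|\le\delta^2w$.
\end{definition}

We write $T_w$ for the self-adjoint operator on $\fH_1$ with quadratic form
$\int w|\psi|^2$, and $T_w^{(i)}$ for its action on the variable $z_i$. If
$w\to\infty$ at infinity, then $T_w$ has compact resolvent by Montel's
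theorem. We also set
\[
 I_w(\Psi)=\re\sum_{i<j}\int\big(w(z_i)+w(z_j)\big)\,\overline{P_{ij}\Psi}\;\Psi\;.
\]

\begin{lemma}[Estimates for slow weights]\label{lem:slow}
There is a universal $\delta_0\in(0,1]$ with the following properties. Let $w$
be $\delta$-slow, where $\delta\le\delta_0$.
\begin{enumerate}
\item For all $x$ we have $\int|\Pi(z,x)|^2w(z)\dd z\le2w(x)$.
\item If $\int w\rho<\infty$, then $\int w(z_1)|P_{12}\Psi|^2<\infty$ and
\[
 I_w(\Psi)\ge\frac32\int wq-C\delta^4\int w\rho\;.
\]
\item If $\chi$ is bounded and $\delta_0$-slow, then $T_\chi$ is bounded on the
form domain of $T_w$, and on this domain
$\re\int w\,\bar\psi\,T_\chi\psi\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $w(x+r)\le e^{\delta|r|}w(x)$, which gives (1) for small $\delta_0$.
By Taylor's formula,
\begin{align}
 |w(x+r)-w(x)|&\le\delta|r|e^{|r|}w(x)\;,\label{eq:slow1}\\
 |w(x+r)+w(x-r)-2w(x)|&\le\delta^2|r|^2e^{|r|}w(x)\;.\label{eq:slow2}
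\end{align}

The finiteness in (2) follows from \eqref{eq:P} and $q\le n\rho$. Moreover,
\[
 I_w(\Psi)=2\re\iint\big(w(x+r)+w(x-r)\big)e^{-|r|^2}
 \big\langle a(x)^2\Psi,\,a(x+r)a(x-r)\Psi\big\rangle\dd x\dd r\;.
\]
The inner product is $e^{-|r|^2}$ times an entire function of $r$, whose value
at $r=0$ is $q(x)$. If $w(x+r)+w(x-r)$ is replaced by $2w(x)$, the mean value
property therefore gives $2\int wq$. By \eqref{eq:slow2} and
Lemma~\ref{lem:dens}, the error made in this replacement is at most
\begin{align*}
 &2\delta^2\iint w(x)|r|^2e^{|r|-|r|^2}\sqrt{q(x)\big(m(x+r)+m(x-r)\big)}\dd x\dd r\\
 &\qquad\le C\delta^2\Big(\int wq\Big)^{1/2}\Big(\int wm\Big)^{1/2}
 \le\frac14\int wq+C\delta^4\int w(\rho+q)\;.
\end{align*}
This proves (2) for small $\delta_0$.

For (3), note that $T_\chi\psi(z)=\int\Pi(z,u)\chi(u)\psi(u)\dd u$. The
boundedness follows from Young's inequality and $w(z)\le e^{|z-u|}w(u)$. The
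function $\Gamma(z,u)=\re\big(\overline{\psi(z)}\Pi(z,u)\psi(u)\big)$ is
symmetric, and $\int\Gamma(z,u)\dd u=|\psi(z)|^2$. Hence
\[
 \re\int w\,\bar\psi\,T_\chi\psi=\int w\chi|\psi|^2
 -\frac12\iint\big(w(z)-w(u)\big)\big(\chi(z)-\chi(u)\big)\Gamma(z,u)\dd z\dd u\;.
\]
We use $2|\Gamma(z,u)|\le e^{-|z-u|^2/2}(|\psi(z)|^2+|\psi(u)|^2)$, symmetry,
and \eqref{eq:slow1} for both weights. The double integral is then at most
$C\delta_0^2\int w\chi|\psi|^2$ in absolute value, and (3) follows.
\end{proof}

\section{A local Bochner inequality}\label{sec:bochner}

By analogy with \cite{EMT15} we put
\[
 \cA=\ip{\Psi,H\Psi}\;,\qquad
 \cB=\|H\Psi\|^2=\sum_{e,e'}\ip{P_e\Psi,P_{e'}\Psi}\;,
\]
where $e$ and $e'$ run through the two-element subsets of $\{1,\dots,n\}$.
Expansions of this kind also underlie the gap criteria of Knabe \cite{Kn88}
and Caputo \cite{Ca08}, and the proof in \cite{OAI26a}. Our aim is a lower
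bound that makes no use of pairs $e,e'$ lying far apart in the plane.

\subsection{Decomposition of $\cB$}

The terms with $e=e'$ add up to $\cA$. If $e$ and $e'$ share one particle,
they span a \emph{triangle}. If they are disjoint, then $P_e$ and $P_{e'}$
commute, and we speak of a \emph{square}. Accordingly,
\[
 \cB=\cA+\Bt+\Bs\;,
\]
where
\[
 \Bt=n(n-1)(n-2)\ip{P_{12}\Psi,P_{13}\Psi}\;,\qquad
 \Bs=\binom n2\binom{n-2}2\|P_{12}P_{34}\Psi\|^2\;.
\]
Quantities that involve more than $n$ particles are understood to be zero.

For triangles we use the orthonormal coordinates
\[
 Z=\frac{z_1+z_2+z_3}{\sqrt3}\;,\qquad \eta=\frac{z_1-z_2}{\sqrt2}\;,\qquad
 \xi=\frac{z_1+z_2-2z_3}{\sqrt6}\;,
\]
and we write
\[
 P_{12}\Psi=\sum_{\ell\ge0}e_0(\eta)e_\ell(\xi)\,\Theta_\ell(Z,z_4,\dots,z_n)\;,
 \qquad t_\ell=\binom n2(n-2)\|\Theta_\ell\|^2\;.
\]
The images of $\xi$ under the three cyclic permutations of $z_1,z_2,z_3$ sum to
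zero. As $\Psi$ is symmetric, this implies
\begin{equation}\label{eq:t1}
 t_1=0\;.
\end{equation}

For squares we expand $P_{12}P_{34}\Psi$ in the same way in the functions
$e_\ell\big((z_1+z_2-z_3-z_4)/2\big)$. Let $s_\ell$ be $\binom n2\binom{n-2}2$
times the squared norm of the $\ell$-th component. Then
$\Bs=\sum_{\ell\ge0}s_\ell$. The contribution of nearby pairs is
\[
 \Bl=\sum_{\ell=0}^6s_\ell\;.
\]

\subsection{Estimates for triangles and squares}

For $k,\ell\ge0$ let
\[
 u_{k,\ell}=2^{-k}\Big(-\frac12\Big)^\ell\sum_{j\ge0}\binom kj\binom\ell j(-3)^j\;.
\]

\begin{lemma}[Constraints from Bose symmetry]\label{lem:bose}
We have $\Bt=2\sum_\ell u_{0,\ell}\,t_\ell$. Moreover, for every $k\ge0$,
\begin{equation}\label{eq:bose}
 \cA+\sum_{\ell\ge0}u_{k,\ell}\,t_\ell\ge0\;.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $n\ge3$. Let $S_{ij}$ exchange $z_i$ and $z_j$. The map
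$S_{23}$ fixes $Z$ and sends
\[
 \eta\mapsto\tfrac12\eta+\tfrac{\sqrt3}2\xi\;,\qquad
 \xi\mapsto\tfrac{\sqrt3}2\eta-\tfrac12\xi\;.
\]
It preserves the degree in $(\eta,\xi)$, and the coefficient of
$\eta^k\xi^\ell$ in the image of $\eta^k\xi^\ell$ is $u_{k,\ell}$. In
particular $|u_{k,\ell}|\le1$. The function
\[
 \Phi_k=\frac{\eta^k}{\sqrt{k!}}P_{12}\Psi=\sum_\ell e_k(\eta)e_\ell(\xi)\Theta_\ell
\]
thus satisfies $\|\Phi_k\|=\|P_{12}\Psi\|$ and
$\ip{\Phi_k,S_{23}\Phi_k}=\sum_\ell u_{k,\ell}\|\Theta_\ell\|^2$. Since
$P_{13}\Psi=S_{23}\Phi_0$, the formula for $\Bt$ follows.

The function $\Phi_k$ is symmetric in $z_3,\dots,z_n$. Its symmetrisation in
$z_2,\dots,z_n$ is therefore $(n-1)^{-1}(1+\sum_{j\ge3}S_{2j})\Phi_k$.
Symmetrisation is an orthogonal projection, so that
\[
 \|\Phi_k\|^2+(n-2)\ip{\Phi_k,S_{23}\Phi_k}\ge0\;.
\]
Multiplication by $\binom n2$ gives \eqref{eq:bose}.
\end{proof}

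Since $u_{0,\ell}=(-1/2)^\ell$, each odd $\ell\ge3$ enters $\Bt$ with a
negative sign. This is in contrast with the Bernoulli--Laplace model, where
triangles contribute positively. The inequalities \eqref{eq:bose} are
positivity conditions of a type familiar from the theory of reduced density
matrices \cite{Er78}. We combine them with polynomial weights, in the manner of
Delsarte's linear programming bound \cite{De73}, so as to remove all negative
terms but one.

\begin{lemma}[Bound for triangles]\label{lem:triangle}
We have
\[
 \Bt\ge-\frac47\cA+\frac{40}{21}t_0+\frac{80}{189}t_2-\frac{16}{189}t_3\;.
\]
\end{lemma}

\begin{proof}
The polynomial
\[
 \pi(k)=(k-1)(k-7)(k-8)=-56+56\binom k1-26\binom k2+6\binom k3
\]
is nonnegative at all integers $k\ge1$. Lemma~\ref{lem:bose} gives
\begin{equation}\label{eq:LP}
 \sum_{k\ge0}2^{-k}\pi(k)\Big(\cA+\sum_\ell u_{k,\ell}t_\ell\Big)\ge-56\cA-28\Bt\;,
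\end{equation}
because the right-hand side is the term $k=0$. The double sum converges
absolutely.

From $\sum_k\binom kjs^k=s^j(1-s)^{-j-1}$ we obtain $\sum_k2^{-k}\binom kj=2$
and, for $|y|<1$,
\[
 \sum_{k\ge0}\Big(\frac{1+y}2\Big)^ku_{k,\ell}=\frac4{3-y}\Big(\frac{2y}{3-y}\Big)^\ell\;.
\]
Comparing the coefficients of $y^j$ gives
$\sum_k2^{-k}\binom kju_{k,\ell}=2^{\ell+2}\,3^{-j-1}\binom j\ell$.
Consequently $\sum_k2^{-k}\pi(k)=-40$, and $\sum_k2^{-k}\pi(k)u_{k,\ell}$
vanishes for $\ell\ge4$. For $\ell=0,2,3$ the latter sum equals
$-\frac{160}3$, $-\frac{320}{27}$ and $\frac{64}{27}$ respectively. We insert
these values and \eqref{eq:t1} into \eqref{eq:LP} and divide by $28$.
\end{proof}

The remaining term $t_3$ is controlled by nearby squares. The proof averages
the square of an auxiliary operator over a symmetry group. This device was used
for fermions on the sphere in \cite{OAI26a}.

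\begin{lemma}[Bound by nearby squares]\label{lem:square}
We have
\[
 t_3\le\frac{729}{176}\Big(\cA+\frac9{16}\Bl\Big)+\frac32t_0\;.
\]
\end{lemma}

\begin{proof}
Let $\beta=4/\sqrt{10}$ and $X=(1-a_0^*a_0)B_4+\beta\,a_1^*a_0B_5$. The
commutation relations, together with $a_0^2=\sqrt2B_0$ and $a_0a_1=B_1$, give
\begin{align*}
 \|X\Psi\|^2&=\|B_4\Psi\|^2\\
 &\quad-\|a_0B_4\Psi\|^2+2\beta\re\ip{a_1B_4\Psi,a_0B_5\Psi}+\beta^2\|a_0B_5\Psi\|^2\\
 &\quad+2\|B_0B_4\Psi\|^2-2\sqrt2\beta\re\ip{B_1B_4\Psi,B_0B_5\Psi}+\beta^2\|B_1B_5\Psi\|^2\;.
\end{align*}
We replace $\Psi$ by $\tau_x^*\Psi$ and integrate over $x$, using
\eqref{eq:average} with $k=2,3,4$ for the three lines.

The first line yields $\cA/2$. For the second, observe that
\[
 \ip{a_iB_p\Psi,a_jB_{p'}\Psi}
 =\binom n2(n-2)\big\langle\Psi,|v_p\otimes e_i\rangle\langle v_{p'}\otimes e_j|\Psi\big\rangle\;.
\]
Apply \eqref{eq:binom} with $\sigma=1/3$, $\zeta=(z_1+z_2)/\sqrt2$ and
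$\zeta'=z_3$. The second line then yields $-\frac13\sum_{\ell\le5}f_\ell t_\ell$, where
\[
 f_\ell=b_4^{1/3}(\ell)+\frac{12\ell-28}5\,b_5^{1/3}(\ell)\;.
\]
For the third line take $\sigma=1/2$ and $\zeta'=(z_3+z_4)/\sqrt2$. It yields
$\frac14\sum_{\ell\le6}d_\ell s_\ell$, where
\[
 d_\ell=2b_4^{1/2}(\ell)-\frac85(5-2\ell)\,b_5^{1/2}(\ell)
 +\frac4{15}(6-2\ell)^2\,b_6^{1/2}(\ell)\;.
\]
The values of these coefficients are
\[
\begin{array}{c|ccccccc}
 \ell&0&1&2&3&4&5&6\\\hline
 243f_\ell&-656/5&-160&8&88&43&32/5&0\\
 40d_\ell&1&6&20&40&45&26&6
\end{array}
\]
Since $\|X\tau_x^*\Psi\|^2\ge0$ and $t_1=0$, we arrive at
\[
 \frac1{729}\Big(88t_3-\frac{656}5t_0\Big)\le\frac12\cA+\frac9{32}\Bl\;.
\]
The claim follows because $656/440\le3/2$.
\end{proof}

\begin{proposition}[Local Bochner inequality]\label{prop:bochner}
For every $n$ and every $\Psi\in\fH_n$,
\[
 \cA+\Bt+\frac15\Bl\ge\frac1{13}\cA\;.
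\]
\end{proposition}

\begin{proof}
Insert Lemma~\ref{lem:square} into Lemma~\ref{lem:triangle}. The coefficients
of $t_0$ and $t_2$ remain positive, and
$\frac{16}{189}\cdot\frac{729}{176}=\frac{27}{77}$. Finally,
$1-\frac47-\frac{27}{77}=\frac6{77}>\frac1{13}$ and
$\frac{27}{77}\cdot\frac9{16}<\frac15$.
\end{proof}

\begin{remark}\label{rem:gap}
Adding the remaining squares gives $H^2\ge H/13$, and hence
$\ip{\Psi,H\Psi}\ge\frac1{13}\dist(\Psi,\ker H)^2$. We claim no novelty for the
existence of a gap. When $\cA$ is large, the inequality $\cB\ge\cA/13$ is
trivial, since $\cB\ge\cA^2$. Proposition~\ref{prop:bochner} remains
informative in that regime.
\end{remark}

\section{A criterion for ground states}\label{sec:crit}

Fix $N$ and a $\delta_0$-slow potential $V$ that tends to infinity. On
$\cF_N=\bigoplus_{n=0}^N\fH_n$ consider the operator $K$ which acts on $\fH_n$
as
\[
 K=H+\sum_{i=1}^nT_V^{(i)}-\mu n\;.
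\]
The constant $\mu>0$ is chosen below. The operator $K$ has compact resolvent,
and we denote its lowest eigenvalue by $E$. Since $H$ is bounded on $\cF_N$
and the $T_V^{(i)}$ are commuting positive operators, the domain of $K$ in
$\fH_n$ is contained in that of each $T_V^{(i)}$.

We measure the interaction energy near a point $x\in\C$ by
$h_x=\tau_xh\tau_x^*$, where
\[
 h=\sum_{p=0}^{12}B_p^*B_p=\sum_{i<j}Q_{ij}\;,\qquad
 Q=\sum_{p=0}^{12}|v_p\rangle\langle v_p|\;.
\]
The next lemma bounds this local energy by the excess of the total energy over
its minimum. Its proof multiplies an eigenvalue equation by a weight in one
variable, as in the argument of Benguria and Lieb for the maximal ionisation
of atoms \cite{Li84}.

\begin{lemma}[Removing one particle]\label{lem:local}
There is a universal $\mu\in(0,\frac1{100}]$ such that, for all $N$ and $V$ as
above and all $x\in\C$,
\[
 h_x\le2(K-E)+\frac1{20}\qquad\text{on }\cF_N\;.
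\]
\end{lemma}

\begin{proof}
Conjugation by $\tau_x$ fixes $H$ and translates $V$, so we may take $x=0$.
Let $\Phi\in\fH_n$ be a normalised ground state of $K'=K-h/2$ on $\cF_N$, with
eigenvalue $E'$. Then
\[
 K-\tfrac12h\ge E'=\ip{\Phi,K\Phi}-\tfrac12\ip{\Phi,h\Phi}\ge E-\tfrac12\ip{\Phi,h\Phi}\;.
\]
It thus suffices to prove that $\ip{\Phi,h\Phi}\le1/20$. We may assume
$n\ge2$. In the rest of this proof all densities are those of $\Phi$.

Let $R\ge\max\{11,3/\delta_0\}$, and put
\[
 \mu=R^{-4}\;,\qquad \chi(z)=\big(1+|z|^2/R^2\big)^{-2}\;,\qquad \cE=\int\chi q\;.
\]
The weight $\chi$ is $(3/R)$-slow, and it satisfies $\int\chi=R^2$ and
$0\le1-\chi(z)\le2|z|^2/R^2$. By Lemma~\ref{lem:dens},
\begin{equation}\label{eq:mass}
 \int\chi\rho\le R^2+\cE/2\;.
\end{equation}
Since $\chi$ is radial, we have
\[
 \cE=\sum_p\|B_p\Phi\|^2\int\chi(z)\,2|v_p(z,z)|^2\dd z\;.
\]
Under the probability measure $2|v_p(z,z)|^2\dd z$, the mean of $|z|^2$ is
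$(p+1)/2$. For $p\le12$ the last integral is therefore at least
$1-13/R^2\ge8/9$, whence
\begin{equation}\label{eq:hE}
 \ip{\Phi,h\Phi}\le\tfrac98\cE\;.
\end{equation}

Let $K''$ denote $K'$ acting on the variables $z_2,\dots,z_n$. On
$\fH_1\otimes\fH_{n-1}$ the operators $K''-E'$ and $T_\chi^{(1)}$ are
nonnegative and commute. The eigenvalue equation reads
\[
 (K''-E')\Phi=\Big(\mu-T_V^{(1)}-\sum_{j\ge2}\big(P_{1j}-\tfrac12Q_{1j}\big)\Big)\Phi\;.
\]
Take the inner product with $nT_\chi^{(1)}\Phi$. The left-hand side becomes
nonnegative. Also $\re\ip{T_\chi^{(1)}\Phi,T_V^{(1)}\Phi}\ge0$, by
Lemma~\ref{lem:slow}(3) applied in the variable $z_1$. Using the symmetry of
$\Phi$ we obtain
\begin{equation}\label{eq:BL}
 I_\chi(\Phi)\le\mu\int\chi\rho+\ip{\Phi,h\Phi}
 +\frac12\binom n2\Big|\big\langle\big(2-\chi(z_1)-\chi(z_2)\big)\Phi,\,Q_{12}\Phi\big\rangle\Big|\;.
\end{equation}

The kernel of $Q$ is a fixed polynomial times a Gaussian. With
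$G(z)=e^{-|z|^2/4}$, it follows that
\[
 \big(2-\chi(z_1)-\chi(z_2)\big)\,|Q(z_1,z_2;u_1,u_2)|\le CR^{-2}G(z_1)G(z_2)G(u_1)G(u_2)\;.
\]
By Lemma~\ref{lem:dens} and the bound $G\le C\chi$, the last term of
\eqref{eq:BL} is at most
\[
 CR^{-2}\Big(\iint G(z)G(u)\sqrt{\rho_2(z,u)}\dd z\dd u\Big)^2
 \le CR^{-2}\int G\,(1+q)\le CR^{-2}(1+\cE)\;.
\]
We bound the left-hand side of \eqref{eq:BL} from below by
Lemma~\ref{lem:slow}(2), and insert \eqref{eq:mass} and \eqref{eq:hE}. This gives
\[
 \tfrac32\cE\le\tfrac98\cE+CR^{-2}(1+\cE)\;.
\]
As $\cE$ is finite, a sufficiently large universal $R$ forces $\cE\le1/25$.
By \eqref{eq:hE} we then have $\ip{\Phi,h\Phi}\le1/20$.
\end{proof}

From now on $\mu$ is the constant of Lemma~\ref{lem:local}.

\begin{proposition}[Removing a pair]\label{prop:crit}
If $\Psi\in\fH_n$ is a normalised ground state of $K$ on $\cF_N$, then
\[
 \ip{\Psi,H\Psi}\le-30\,I_V(\Psi)\;.
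\]
In particular, $H\Psi=0$ if $I_V(\Psi)\ge0$.
\end{proposition}

\begin{proof}
We may assume $n\ge2$. Let $\widetilde K$ denote $K$ acting on
$z_3,\dots,z_n$, and put
\[
 \cD=\binom n2\ip{P_{12}\Psi,(\widetilde K-E)\Psi}
 =\sum_p\ip{B_p\Psi,(K-E)B_p\Psi}\ge0\;.
\]
By the eigenvalue equation,
\[
 (\widetilde K-E)\Psi=\Big(2\mu-T_V^{(1)}-T_V^{(2)}-P_{12}-\sum_{j\ge3}(P_{1j}+P_{2j})\Big)\Psi\;.
\]
Lemma~\ref{lem:slow}(2) shows that $P_{12}\Psi$ lies in the form domains of
$T_V^{(1)}$ and $T_V^{(2)}$. Hence
\begin{equation}\label{eq:D}
 \cA+\Bt+\cD=2\mu\cA-I_V(\Psi)\;.
\end{equation}

Next we bound the nearby squares by $\cD$. Let $\Psi_x=\tau_xB_0\tau_x^*\Psi$
be the vector obtained by deleting a pair at $x$. By \eqref{eq:binom} with
$\sigma=1/2$ and \eqref{eq:average} with $k=4$,
\[
 \int\ip{\Psi_x,h_x\Psi_x}\dd x=\sum_{p=0}^{12}\int\|B_0B_p\tau_x^*\Psi\|^2\dd x
 =\frac14\sum_\ell s_\ell\sum_{p=0}^{12}2^{-p}\binom p\ell\ge\frac14\Bl\;.
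\]
Indeed, the inner sum is twice the probability of more than $\ell$ heads in
$13$ tosses of a fair coin, and so it is at least $1$ for $\ell\le6$. On the
other hand, \eqref{eq:average} gives
$\int|\tau_xv_0\rangle\langle\tau_xv_0|\dd x=\frac12P_{12}$. Therefore
\[
 \int\|\Psi_x\|^2\dd x=\tfrac12\cA\;,\qquad
 \int\ip{\Psi_x,(K-E)\Psi_x}\dd x=\tfrac12\cD\;.
\]
Applying Lemma~\ref{lem:local} to each $\Psi_x$, we conclude that
$\frac14\Bl\le\cD+\frac1{40}\cA$.

Proposition~\ref{prop:bochner}, the inequality $\cD\ge0$ and \eqref{eq:D} now
yield
\[
 \frac1{13}\cA\le\cA+\Bt+\frac45\cD+\frac1{50}\cA
 \le\Big(2\mu+\frac1{50}\Big)\cA-I_V(\Psi)\;.
\]
The result follows, since $\mu\le\frac1{100}$ and
$\frac1{13}-\frac1{25}>\frac1{30}$.
\end{proof}

\section{The yrast curve}\label{sec:yrast}

For a harmonic potential the criterion shows that the interaction energy
vanishes exactly. This gives the main part of Theorem~\ref{thm:yrast}.

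\begin{theorem}[Kink at the Laughlin state]\label{thm:kink}
There is a universal $c_1>0$ such that, for all $N\ge2$,
\[
 H\ge\frac{c_1}N\big(N(N-1)-\cL\big)\qquad\text{on }\fH_N\;.
\]
\end{theorem}

\begin{proof}
Put $\alpha=2/\delta_0^2$, $\omega=\mu/(2N+\alpha)$ and
$V(z)=\omega(|z|^2+\alpha)$. This potential is $\delta_0$-slow, and
$T_Ve_j=\omega(j+1+\alpha)e_j$. On $\fH_n$ we thus have
\[
 K=H+\omega\big(\cL+n-2Nn\big)\;.
\]
The projection $P_{12}$ preserves the total degree in $z_1,z_2$, so it commutes
with the positive operator $T_V^{(1)}+T_V^{(2)}$. Hence $I_V\ge0$.

By Proposition~\ref{prop:crit}, a ground state $\Psi\in\fH_n$ of $K$ lies in
$\ker H$, where $\cL\ge n(n-1)$. It follows that
\[
 E\ge\omega(n^2-2Nn)\ge-\omega N^2\;.
\]
On $\fH_N$ the inequality $K\ge-\omega N^2$ says that
$H\ge\omega(N(N-1)-\cL)$. Since $H\ge0$, this remains true for every smaller
positive $\omega$, and we may take $c_1=\mu/(2+\alpha)$.
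\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:yrast}]
Write
\[
 y(L)=\frac{N^3}{N+L}-N=\frac{N\big(N(N-1)-L\big)}{N+L}\;.
\]

\emph{Lower bound.} The function $y$ is convex, and it is negative for
$L>N(N-1)$. It is therefore enough to show that $\Delta_N(L)\ge c\,y(L)$ for
integers $L\le N(N-1)$. If $N+L\ge N^2/16$, then
$y(L)\le16(N(N-1)-L)/N$, and Theorem~\ref{thm:kink} gives
$\Delta_N(L)\ge c_1y(L)/16$.

Suppose that $N+L<N^2/16$, and let $\Psi\in\fH_N$ be normalised with
$\cL\Psi=L\Psi$. Then $\int\rho=N$ and $\int|z|^2\rho=N+L$. At least half of
the mass of $\rho$ lies in the disc $|z|^2\le2(N+L)/N$, whose measure is
$2(N+L)/N$. By Lemma~\ref{lem:dens} and the Cauchy--Schwarz inequality,
\[
 \ip{\Psi,H\Psi}\ge\int\rho^2-N\ge\frac{N^3}{8(N+L)}-N
 \ge\frac{N^3}{16(N+L)}\ge\frac{y(L)}{16}\;.
\]

\emph{Upper bound.} For $M\ge1$ consider the maximally mixed state of $N$
bosons in the span of $e_0,\dots,e_{M-1}$. By unitary invariance, its one- and
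two-particle marginals are maximally mixed on this span and on its symmetric
square. The mean of $\cL$ is thus $L_M=N(M-1)/2$. Only $v_0,\dots,v_{2M-2}$
fail to be orthogonal to the symmetric square. Computing the mean of $H$ and
using Jensen's inequality, we get
\[
 Y_N(L_M)\le\binom N2\frac{2M-1}{M(M+1)/2}\le\frac{2N^2}{M+1}=\frac{N^3}{N+L_M}\;.
\]
The function $Y_N$ is nonincreasing, being convex, nonnegative and eventually
zero. As $N+L_{M+1}\le\frac32(N+L_M)$, we deduce that
\begin{equation}\label{eq:upper}
 Y_N(L)\le\frac32\,\frac{N^3}{N+L}\qquad\text{for all }L\ge0\;.
\end{equation}
Let $L_*=N^2/2-N$. For $L\le L_*$, \eqref{eq:upper} gives $Y_N(L)\le3y(L)$.
For $L_*\le L\le N(N-1)$, convexity and the bound $Y_N(L_*)\le3N$ give
\[
 Y_N(L)\le\frac6N\big(N(N-1)-L\big)\le6y(L)\;.\qedhere
\]
\end{proof}

\section{General traps}\label{sec:trap}

We prove a form of Theorem~\ref{thm:trap} that involves no scaling. The
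constants $\delta_0$ and $\mu$ are those of Lemmas~\ref{lem:slow}
and~\ref{lem:local}.

\begin{theorem}\label{thm:slowtrap}
Let $V$ be $\delta$-slow with $\delta\le\delta_0$, and let $V$ tend to infinity
at infinity. Suppose that the set $\Omega=\{V\le\mu/4\}$ has measure at least
$8N/\mu$. Then every normalised ground state $\Psi$ of $H+\sum_iT_V^{(i)}$ on
$\fH_N$ satisfies
\[
 \ip{\Psi,H\Psi}\le C\delta^4N\;.
\]
\end{theorem}

\begin{proof}
We first show that $K$ has no ground state on $\cF_N$ with fewer than $N$
particles. Suppose that $\Phi\in\fH_n$ is such a state, normalised and with
density $\rho_\Phi$. For $x\in\C$ put $a=a(x)$. Both $a\Phi$ and $a^*\Phi$
belong to $\cF_N$. They lie in the domain of $K$, because $V$ grows at most
exponentially and so $\Pi(\cdot,x)$ is in the domain of $T_V$. Hence
\begin{align*}
 0&\le\ip{a^*\Phi,(K-E)a^*\Phi}+\ip{a\Phi,(K-E)a\Phi}
 =\big\langle\Phi,[a,[K,a^*]]\Phi\big\rangle\\
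 &=\int|\Pi(z,x)|^2\big(V(z)+4\rho_\Phi(z)\big)\dd z-\mu\;,
\end{align*}
where we used $H=\int a(z)^{*2}a(z)^2\dd z$. By Lemma~\ref{lem:slow}(1), it
follows that
\[
 4\int|\Pi(z,x)|^2\rho_\Phi(z)\dd z\ge\mu/2\qquad\text{for }x\in\Omega\;.
\]
Integration over $\Omega$ gives $4n\ge4N$, a contradiction.

Thus $\Psi$ is a ground state of $K$ on $\cF_N$. Comparison with the vacuum
shows that $E\le0$, so the density of $\Psi$ satisfies $\int V\rho\le\mu N$.
Proposition~\ref{prop:crit} and Lemma~\ref{lem:slow}(2) now give
\[
 \ip{\Psi,H\Psi}\le-30\,I_V(\Psi)\le C\delta^4\int V\rho\le C\delta^4N\;.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trap}]
The potential $V(z)=g^{-1}U(z/\sqrt N)$ is $\delta$-slow with
$\delta=A/\sqrt N$, and $\delta\le\delta_0$ for $N\ge A^2/\delta_0^2$. The
measure of $\{V\le\mu/4\}$ is $N$ times that of $\{U\le g\mu/4\}$. Choose $g_0$
such that $\{U\le g_0\mu/4\}$ has measure at least $8/\mu$. The second
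inequality of the theorem then follows from Theorem~\ref{thm:slowtrap}, and
the first from Remark~\ref{rem:gap}.
\end{proof}

We close by showing that $g_0$ cannot be replaced by a threshold that tends to
zero with $N$.

\begin{lemma}\label{lem:sharp}
Let $U(x)=1+|x|^2$, $N\ge2$ and $0<g<1/6$. Then every ground state of
\eqref{eq:trap} is orthogonal to $\ker H$.
\end{lemma}

\begin{proof}
Up to an additive constant, the operator \eqref{eq:trap} is $gH+\cL/N$. It
commutes with the projection onto $\ker H$, and on $\ker H$ it is at least
$N-1$. Its lowest eigenvalue is $\min_L\big(gY_N(L)+L/N\big)$. By
\eqref{eq:upper} at $L=N^2/2-N$, this is at most $3gN+N/2-1<N-1$.
\end{proof}

\end{document}
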